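\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\def\P{{\mathsf P}}
\def\E{{\mathsf E}}
\def\Z{\mathbb Z}
\def\eps{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\capa}{cap}

\begin{document}

\title[Transience of weakly vertex-reinforced jump processes]
{Transience of weakly vertex-reinforced jump processes in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The vertex-reinforced jump process on $\Z^d$ with non-decreasing weight function $w$ is known to have finite range when $1/w$ is integrable. For every $d\ge3$, we prove that it is otherwise transient, and converges to Brownian motion up to a time change, as soon as $w$ is almost constant on a long enough initial interval. This covers $w(t)=t^\alpha$, $0<\alpha\le1$, with large initial local times. The result follows from a general theorem on isotropic self-interacting walks. That theorem also applies to non-linearly edge-reinforced walks, to the once-reinforced walk on $\Z^3$ and to walks in isotropic random environments.\\

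\textbf{R\'esum\'e.} Nous montrons qu'en dimension $d\ge3$, un processus de sauts renforc\'e par sites, de poids $w$ croissant et initialement presque constant, est transient si $1/w$ n'est pas int\'egrable. Sa limite d'\'echelle est alors brownienne, \`a changement de temps pr\`es. Cela r\'esulte d'un th\'eor\`eme g\'en\'eral sur les marches auto-interagissantes isotropes.
\end{abstract}

\maketitle

\section{Introduction}

Let $s_0>0$ and let $w:[s_0,\infty)\to(0,\infty)$ be non-decreasing. The vertex-reinforced jump process (VRJP) on $\Z^d$ is the continuous-time process $X$, started at the origin, such that:
\begin{enumerate}
\item[i.] the local time of a site $x$ at time $t$ is $s_0+\int_0^t\mathbf 1_{\{X_s=x\}}\,ds$;
\item[ii.] given the past, $X$ jumps to each neighbour of its position at rate $w(s)$, where $s$ is the current local time of that neighbour.
\end{enumerate}
The process is called \textit{strongly reinforced} if $\int^\infty dt/w(t)<\infty$, and \textit{weakly reinforced} otherwise.

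The linear case $w(t)=t$ was proposed by Werner and first studied by Davis and Volkov \cite{DV}. Sabot and Tarr\`es \cite{ST} showed that it is a time-changed mixture of Markov processes, governed by a supersymmetric sigma model. With the estimates of Disertori, Spencer and Zirnbauer \cite{DSZ}, this gives transience for $d\ge3$ and large $s_0$. See \cite{DST} for the linearly edge-reinforced walk and \cite{SZ} for invariance principles. No such representation is available for general $w$. Raimond and Nguyen \cite{RN} proved localization on complete graphs for $w(t)=t^\alpha$, $\alpha>1$. Collevecchio, Nguyen and Volkov \cite{CNV} studied localization and recurrence on $\Z$. Collevecchio and Nguyen \cite[Theorem 1.2(a)]{CN} then proved that, for non-decreasing $w$, a strongly reinforced process on a graph of bounded degree a.s.\ has finite range. To our knowledge, transience on $\Z^d$ has not been established in the literature for any weight $t^\alpha$ with $0<\alpha<1$.

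The closest results without an exact representation concern the once-reinforced walk, whose edge weights take only two values. Sidoravicius conjectured that it is transient for $d\ge3$ when these values are close. Elboim and Kozma \cite{EK} proved this for $d\ge6$, and Collevecchio and Tarr\`es \cite{CT} for $d\ge4$, in both cases with an invariance principle. Their proofs use the fact that the walk seldom meets its distant past. Renormalization arguments reaching $d=3$ exist for Markovian walks in weakly disordered isotropic environments, see Bricmont and Kupiainen \cite{BK} and Bolthausen and Zeitouni \cite{BZ}.

Our aim is to show that, for every $d\ge3$, trapping in a finite set is the only way in which an initially small reinforcement can prevent transience. We prove this for a class of walks defined by locality and symmetry, with no reversibility and no bound on the eventual strength of the interaction. Section \ref{s:main} states the results and outlines the proof. Section \ref{s:prelim} collects notation and standard estimates. In Section \ref{s:boxes} we set up an induction over scales, whose two steps are carried out in Sections \ref{s:pass} and \ref{s:irr}. In Section \ref{s:end} we start the induction and apply it to reinforced processes.

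\section{Main results and outline of proof}\label{s:main}

Throughout, $d\ge3$. Two finite paths are \textit{$s$-close} if they can be traversed, pauses being allowed, so that the two positions always stay within sup-distance $s$. Let $Z$ be simple random walk from $0$. A nearest-neighbour process $X$ started at $0$ has a \textit{Brownian trace} if it is a.s.\ unbounded and there are $c,r_0>0$ with the following property.
\begin{quote}
For every $r\ge r_0$, one can couple $X$ and $Z$ so that, with probability at least $1-r^{-c}$, the path of $X$ up to its exit from $[-r,r]^d$ is $r^{1-c}$-close to an initial segment of $Z$.
\end{quote}
By Donsker's theorem, the rescaled path then converges to Brownian motion up to a time change. Moreover $X$ is transient. Indeed, the probability that it comes within distance $r^{1-c}$ of $0$ between its exits from $[-r/2,r/2]^d$ and $[-r,r]^d$ is $O(r^{-c})$, which is summable over dyadic $r$.

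\begin{theorem}\label{t:vrjp}
There are $t_0,\delta>0$, depending only on $d$, such that if
\[
\int_{s_0}^\infty\frac{dt}{w(t)}=\infty
\qquad\text{and}\qquad
w\Big(s_0+\frac{t_0}{w(s_0)}\Big)\le(1+\delta)\,w(s_0),
\]
then the VRJP is a.s.\ transient and its jump chain has a Brownian trace.
\end{theorem}

By \cite{CN}, the integral condition is necessary. In particular, for $w(t)=t^\alpha$ and $s_0\ge\max(1,t_0/\delta)$, the process is transient if $0<\alpha\le1$ and has finite range if $\alpha>1$.

We now describe the general class. Let $\mathcal G$ be the group of the $2^dd!$ linear isometries of $\Z^d$. We are given a countable set of \textit{marks} on which $\mathcal G$ acts, and each mark determines a unit vector, equivariantly. Every site carries a finite list of marks. In a \textit{reinforced step} from $x$, a mark is drawn and appended to the list of $x$, and the walker moves by the corresponding vector. The law of the mark is a function of the lists at $x$ and at its neighbours. This function, called the \textit{rule}, commutes with translations and with $\mathcal G$. The \textit{self-interacting walk} starts at $0$ with empty lists and makes only reinforced steps.

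An \textit{$x$-process} is an adapted evolution of the walker and of the lists of the following kind. At each time, depending on the past, either a reinforced step is made, or the walker is moved arbitrarily and the lists at graph distance at least $2$ from $x$ are changed arbitrarily. When the walker is at $x$, the step must be reinforced.

\begin{hypothesis}[no trapping]\label{h:E}
For every $x$-process, with any initial lists, a.s.\ if $x$ is visited infinitely often then so is each of its neighbours.
\end{hypothesis}

\begin{hypothesis}[initial weakness, with parameters $N,\eta$]\label{h:W}
There is a law $\mu$ on marks, under which the step is uniform, such that the following holds. For every $x$-process whose lists at $x$ and at its neighbours are initially empty, with probability at least $1-\eta$, each of the first $N$ marks at $x$ is drawn from a law within total variation distance $\eta$ of $\mu$.
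\end{hypothesis}

\begin{theorem}\label{t:gen}
There are $N$ and $\eta>0$, depending only on $d$, such that every self-interacting walk satisfying Hypotheses \ref{h:E} and \ref{h:W} is a.s.\ transient and has a Brownian trace. The constants $c,r_0$ depend only on $d$.
\end{theorem}

\begin{corollary}\label{c:other}
There are $n_0$ and $\delta>0$, depending only on $d$, such that the following walks are a.s.\ transient and have a Brownian trace.
\begin{enumerate}
\item[(a)] The edge-reinforced walk in which an edge crossed $n$ times has weight $w(n)>0$, where $w$ is non-decreasing, $\sum_n1/w(n)=\infty$ and $w(n_0)\le(1+\delta)w(0)$.
\item[(b)] The annealed walk in an i.i.d.\ environment with $\mathcal G$-invariant law, whose transition probabilities at a site are a.s.\ positive and, with probability at least $1-\delta$, are all within $\delta$ of $1/(2d)$.
\end{enumerate}
\end{corollary}

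Part (a) contains the once-reinforced walk on $\Z^3$, as well as sublinear and linear weights. For the linear models we obtain a proof of transience that does not use supersymmetry. Part (b) is a version of results of \cite{BK,BZ} without uniform ellipticity. Unlike \cite{BK,SZ,EK,CT}, we do not identify the time change. Our hypotheses give no quantitative control of the time spent in rare places.

Let us outline the proof. We regard a cube as a black box, into which an adversary sends the walker and from which the walker comes out. This adversary is essentially the demon of \cite{EK}. We prove by induction over scales that switching off the interaction in a central cube of side $\ell$ can be detected from outside only with probability $\eps=\ell^{-1/2}$. No approximation is made to what happens inside the box. An idea from cryptography \cite{MPR,LM} then lets us treat the interaction in the cube as an arbitrary defect, present with probability $\eps$.

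To pass to scale $L=M\ell$, we expand to first order in these defects. This leaves simple random walk with a single defect, which has a memory but can be taken symmetric. We show in Section \ref{s:irr} that its effect, up to $O(M^{-d-1})$, is that of a change of conductivity. The sum of these effects over the $M^d$ small cubes is a boundary term, which we cancel by a small drift placed where the interaction is off. Up to logarithms, $\eps$ is thus replaced by $\eps/M$. The use of isotropy goes back to \cite{BK}, and the tuning of one marginal parameter is a standard device of renormalization.

The induction hypothesis only covers a limited number of passages through each cube. Beyond that number we know nothing, so heavily visited regions might spread. We rule this out in Section \ref{s:pass}, by showing that many heavily visited cubes produce many long excursions. Related counting arguments appear in \cite{EK,CT}.

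\section{Preliminary notations and remarks}\label{s:prelim}

Distances are in the sup norm, and $\nabla$ is the centred discrete gradient. If $Q$ is a cube of odd side $r$ and centre $z\in\Z^d$, we put $aQ=\{x\in\Z^d:|x-z|\le ar/2\}$. We call $Q$ a \textit{grid $r$-cube} if $z\in r\Z^d$.

For $U\subset U'$, a \textit{passage} from $U$ out of $U'$ is a piece of path that starts in $U$ and ends outside $U'$. Let $n_t(U,U')$ be the maximal number of successive such passages completed by time $t$, and put
\[
n_t(Q)=n_t(Q,3Q),\qquad n_t^+(Q)=n_t(1.1Q,2.9Q),\qquad n_t^-(Q)=n_t(0.9Q,3.1Q).
\]
We omit $t$ when counting along a whole finite path. If two paths are $r/100$-close, the count $n(Q)$ of one lies between the counts $n^-(Q)$ and $n^+(Q)$ of the other. We set $N_r=\lfloor\log^3r\rfloor$.

We use the following classical facts. See \cite{LL} for the first two.

1. \textbf{Green function and capacity.} The Green function of $Z$ satisfies $G(x,y)\asymp(1+|x-y|)^{2-d}$. For fixed $a<b$, the same holds on $aQ$ for the Green function $G_{bQ}$ of the walk killed outside $bQ$, and a walk started outside $bQ$ avoids $aQ$ with probability bounded below. A finite set $E$ has $\capa(E)\ge c|E|^{1-2/d}$, and is hit from distance $s$ with probability at most $C\capa(E)s^{2-d}$. For a cube of side $r$, both $\capa(Q)$ and $\sum_{y\in Q}\P_y(\text{leave $3Q$ before returning to $Q$})$ are of order $r^{d-2}$.

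2. \textbf{Difference estimates.} If $h$ is harmonic and bounded by $1$ on $bQ$, its differences of order $j$ are $O(r^{-j})$ on $aQ$.

3. \textbf{Small drifts.} A \textit{free step with drift} $\mathbf b$, where $|\mathbf b|\le1/2$, goes from $x$ to $x+e$ with probability $(1+\mathbf b(x)\cdot e)/(2d)$ and changes no list. It is \textit{simple} if $\mathbf b(x)=0$. Suppose that we change by at most $\delta$ the drift of some steps of a process, and that the expected number of these steps is at most $s$. By Pinsker's inequality, the law of the process changes by at most $C\delta\sqrt s$ in total variation.

4. \textbf{Strassen's theorem} \cite{Str}. Let $\nu,\nu'$ be probability measures on two countable sets, between which a relation is given. Suppose that $\nu(F)\le\nu'(F')+\delta$ for all $F$, where $F'$ is the set of points related to a point of $F$. Then some coupling gives the relation probability at least $1-\delta$.

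Our parameters depend only on $d$ and are chosen in this order: a large power $A$ of $3$, with $A\ge100\cdot15^d$; a large power $A_1$ of $A$; a large power $L_0$ of $A$; and finally $N$ and $\eta$. We put
\[
K=101A,\qquad Q^*=KQ,\qquad\kappa=\frac1{100d},\qquad L_{k+1}=M_kL_k,
\]
where $M_k$ is the largest power of $A$ not exceeding $L_k^\kappa$. Sides of grid cubes are always powers of $A$. Unless stated otherwise, constants may depend on $d,A,A_1$, but not on $L_0$ or $k$.

\section{Boxes and the induction over scales}\label{s:boxes}

\subsection{Systems}
A \textit{system} receives successive queries and gives random answers. At each stage the queries form a countable set, and each query has a non-empty countable set of admissible answers. A \textit{transcript} is a finite sequence $\tau=(a_1,b_1,\dots,a_n,b_n)$ of queries and admissible answers. Formally, a system is a function $T\ge0$ of the transcript, with $T(\emptyset)=1$ and $\sum_bT(\tau ab)=T(\tau)$ for all $\tau$ and $a$.

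A \textit{strategy} chooses each query as a function of the previous answers. It may stop, which amounts to ignoring later answers. A randomized strategy is a mixture of strategies, and we condition on its randomness without further comment.

The next lemma and its corollary are variants of results of Maurer, Pietrzak and Renner \cite{MPR} and of Lanzenberger and Maurer \cite{LM}.

\begin{lemma}\label{l:dom}
Let $D\ge0$ satisfy $D(\tau)\le\sum_bD(\tau ab)$ for all $\tau,a$. Suppose that, for every strategy and every $n$, the sum of $D$ over the transcripts of length $n$ compatible with the strategy is at most $\eps$. Then $D\le\eps T$ for some system $T$.
\end{lemma}

\begin{proof}
Let $V(\tau)$ be the supremum, over strategies and $n\ge0$, of the sum of $D$ over the compatible continuations of $\tau$ by $n$ queries. Then $V\ge D$ and $V(\emptyset)\le\eps$. These sums increase with $n$, so $V(\tau)\ge\sum_bV(\tau ab)$. Fix an admissible answer $b_a$ to each query $a$. Put $T(\emptyset)=1$ and
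\[
\eps T(\tau ab)=V(\tau ab)+\mathbf 1_{\{b=b_a\}}\Big(\eps T(\tau)-\sum_{b'}V(\tau ab')\Big).
\]
By induction $\eps T\ge V$, and $T$ is a system.
\end{proof}

With each answer, a system may also produce a \textit{record}, which is not shown to the strategy. We then write $S(\tau,y)$ for the probability of the answers in $\tau$ and of the sequence of records $y$. The \textit{distance} between two such systems is
\[
\sup\sum_{\tau,y}|S(\tau,y)-S'(\tau,y)|,
\]
where the supremum is over strategies and $n$, and $\tau$ runs over the compatible transcripts of length $n$.

\begin{corollary}\label{c:sys}
\begin{enumerate}
\item[(a)] If $S,S'$ are at distance at most $\eps$, there is a system $T$ with $\sum_y|S-S'|(\tau,y)\le\eps T(\tau)$. When records are ignored, $S-S'=\eps(T'-T)$ for another system $T'$.
\item[(b)] Let one strategy interact with two independent systems, and let $p(\cdot,\cdot)$ be the probability that it stops after finitely many queries and accepts. If $S_i,S_i'$ are at distance at most $\eps$ for $i=1,2$, then
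\[
|p(S_1,S_2)-p(S_1',S_2)-p(S_1,S_2')+p(S_1',S_2')|\le\eps^2.
\]
\item[(c)] Suppose that each of two independent systems records a failure at some stage with probability at most $\eps$, under every strategy. Then, under a joint strategy, both do so with probability at most $\eps^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
For (a), apply Lemma \ref{l:dom} to $D=\sum_y|S-S'|$ and put $T'=T+(S-S')/\eps$. In (b), the mixed difference is the sum of $(S_1-S_1')(\tau_1)\,(S_2-S_2')(\tau_2)$ over the accepted pairs of transcripts. It is therefore bounded by $\eps^2p(T_1,T_2)$. For (c), argue in the same way with $D_i(\tau)$ the probability of answering as in $\tau$ and having failed, and let the number of queries tend to infinity.
\end{proof}

\subsection{Worlds and boxes}
Fix a rule satisfying Hypothesis \ref{h:E}. A \textit{world} consists of a set $R\subset\Z^d$ and a drift $\mathbf b$ on its complement. The walker makes reinforced steps from $R$, and free steps with drift $\mathbf b$ elsewhere.

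The \textit{box} of a cube $V$ in a world is the following system, whose lists in $V$ are initially empty. A query specifies a site on the inner boundary of $V$ and the lists on the outer boundary. The walker runs from that site until it leaves $V$. The answer is the exit site, together with the lists on the inner boundary. The lists in $V$ are kept from one query to the next. The exit a.s.\ occurs: otherwise, by Hypothesis \ref{h:E}, the sites visited infinitely often would form a non-empty finite set containing all its neighbours.

A strategy for this box \textit{drives} a process. Between queries we move the walker along a nearest-neighbour path outside $V$. When speaking of driven processes, we allow the very first query to start anywhere in $V$. Since the rule is local, such a process is also driven by a randomized strategy for any cube in the interior of $V$, and by a joint strategy for any two disjoint such cubes.

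For a union $R$ of grid $L_j$-cubes, put
\[
\beta_j^R(x)=L_j^{-1}\,\nabla\dist(\cdot,R)(x)\;\mathbf 1_{\{KL_j<\dist(x,R)\le(K+1)L_j\}},\qquad\beta_j^\emptyset=0.
\]
We shall construct numbers $\theta_j$ with $|\theta_j|\le L_j^{-1/3}$. For a union $R$ of grid $L_k$-cubes, let $W_k(R)$ be the world with reinforced set $R$ and drift $\sum_{j<k}\theta_j\beta_j^R$. Its steps at $x$ depend only on the part of $R$ within distance $L_k/2$ of $x$, and are simple if this part is empty.

A \textit{$k$-world} is obtained from some $W_k(R)$ by adding an \textit{extra drift}, which is bounded by $L_k^{-5/4}$ and vanishes within distance $KL_k$ of $R$. Every $(k+1)$-world is a $k$-world. The self-interacting walk corresponds to $R=\Z^d$, which is a $k$-world for all $k$.

\subsection{The induction hypotheses}
Let $Q$ be a grid $\ell$-cube. The \textit{capped box around $Q$} is the box of $Q^*$, modified in two ways. First, once $n_t(AQ)$ has reached $N_{A\ell}$, all further steps in $Q^*$ are simple. Second, it produces a record, namely the path of the walker with each sojourn in $13Q$ replaced by a single symbol.

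\begin{itemize}
\item[$(\mathrm I_k)$] For every union $R$ of grid $L_k$-cubes and every grid $L_k$-cube $Q\subset R$, the capped boxes around $Q$ in $W_k(R)$ and in $W_k(R\setminus Q)$ are at distance at most $L_k^{-1/2}$.
\end{itemize}

A cube $Q$, whose side $r$ is a power of $A$, is said to \textit{fail} if there are a time $t$ and a grid $(r/A)$-cube $Q'\subset21Q$ such that
\begin{equation}\label{e:fail}
n_t(Q)\le N_r\qquad\text{and}\qquad n_t(Q')>\tfrac12n_t(Q)+\log^2r.
\end{equation}

\begin{itemize}
\item[$(\mathrm P_k)$] If $L_0<r\le AL_{k+1}$, then in every $k$-world, for every process driven by a strategy for $101Q$, the cube $Q$ fails with probability at most $r^{-3/4}$.
\end{itemize}

Call a grid $\ell$-cube $Q'$ \textit{calm} at time $t$ if $n_t(Q')\le4\log^2\ell$.

\begin{lemma}\label{l:chain}
Let $\ell\ge L_0$ and $r$ be powers of $A$ with $\ell^{1+\kappa/2}\le r\le\ell^{1+3\kappa}$. Let $Q$ have side $r$ and be a union of grid $(r/A)$-cubes. Suppose that $n_t(Q)\le N_r$, and that neither $Q$ nor any grid cube in $21Q$ with side in $(\ell,r)$ fails. Then $n_t(Q')\le N_s$ for every grid cube $Q'\subset21Q$ of side $s\in[\ell,r)$, and those of side $\ell$ are calm.
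\end{lemma}

\begin{proof}
Since $N_s/2+\log^2s\le N_{s/A}$, we can descend one scale at a time. At side $A^{-j}r$ we also obtain the bound $2^{-j}N_r+2\log^2r$. At side $\ell$ we have $j\ge c\log\ell$, so this is at most $4\log^2\ell$.
\end{proof}

\subsection{Comparison with free walks}
For a set $F$ of finite paths, we write $X\in F$ if some initial segment of $X$ belongs to $F$.

\begin{lemma}\label{l:comp}
Assume $(\mathrm I_k)$, and put $\ell=L_k$ and $\eps=\ell^{-1/2}$. Let $X$ be driven by a strategy for a cube $V$ in a $k$-world. Let $\mathcal Q$ be a family of at most $m$ grid $\ell$-cubes $Q$ with $2Q^*\subset V$. Let $D$ be the set of sites at distance more than $\ell$ from the complement of $\bigcup\mathcal Q$. Let $F$ be a set of finite paths along which all grid $\ell$-cubes in $\bigcup_{Q\in\mathcal Q}Q^*$ remain calm, and let $F^+$ be the set of paths $2K\ell$-close to a member of $F$. Then
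\[
\P(X\in F)\le\pi_0+m\eps\,\pi_1+m^2\eps^2.
\]
Here $\pi_j$ is the supremum of $\P(Y\in F^+)$ over the adapted nearest-neighbour processes $Y$ with $Y_0=X_0$ that make free steps, with the extra drift of the world, on $D$ minus $j+1$ deterministic cubes of side $3K\ell$. One of these cubes is centred at $X_0$.
\end{lemma}

\begin{proof}
Discard from $\mathcal Q$ the cubes not contained in $R$, and those with $X_0\in Q^*$. Split the others into $15^d$ classes according to their centres modulo $15\ell$. Within a class, the cubes $13Q$ are pairwise non-adjacent. Put $F_0=F$. Let $F_i$ consist of the paths that coincide with a member of $F_{i-1}$ once every sojourn in a cube $13Q$ of class $i$ is replaced by the name of that cube.

Each such enlargement moves paths by at most $13\ell$. Up to $15^d+1$ of them move paths by less than $0.3A\ell$. A passage counted by $n(AQ)$ for the new path therefore yields, for the original path, a passage of a grid $\ell$-cube in $3AQ$. Hence
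\begin{equation}\label{e:nocap}
n(AQ)\le4(3A)^d\log^2\ell<N_{A\ell}\qquad\text{on }F_i,\text{ for all }Q\in\mathcal Q.
\end{equation}

We remove the cubes from $R$ one at a time, class by class, keeping the extra drift. Consider the removal of a cube $Q$ of class $i$. The world changes only inside $Q^*$, where the extra drift vanishes. By \eqref{e:nocap}, capping the box around $Q$ does not change the probability of $\{X\in F_i\}$. Given the outside randomness, this event is determined by the answers and records of the box. Apply Corollary \ref{c:sys}(a) to the first $n$ queries and let $n\to\infty$. This gives
\begin{equation}\label{e:remove}
\P_{\rm before}(X\in F_i)\le\P_{\rm after}(X\in F_i)+\eps\,\P_T(X\in F_i^*).
\end{equation}
Under $\P_T$ the box is replaced by the system $T$, and each sojourn in $Q^*$ is filled in by an arbitrary path from its entrance to its exit. The set $F_i^*$ consists of the paths that coincide with a member of $F_i$ once sojourns in $Q^*$ are replaced by a symbol.

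To bound the last term, continue the removals under $\P_T$, starting from $F_i^*$ and enlarging again for the classes $i,i+1,\dots$. Skip the cubes $Q'$ for which $Q'^*$ meets $Q^*$. For the other cubes, changing the path in $Q^*$ does not affect the counts used in \eqref{e:nocap}, so each removal costs at most $\eps$. The total displacement of paths is at most $2K\ell$. The final process makes free steps on $D$, outside the cubes of side $3K\ell$ centred at $X_0$ and at the centre of $Q$. Thus $\P_T(X\in F_i^*)\le\pi_1+m\eps$. Summing \eqref{e:remove} proves the lemma.
\end{proof}

\section{Control of the number of passages}\label{s:pass}

In this section we prove the first induction step.

\begin{proposition}\label{p:P}
If $(\mathrm I_k)$ and $(\mathrm P_k)$ hold and $|\theta_k|\le L_k^{-1/3}$, then $(\mathrm P_{k+1})$ holds.
\end{proposition}

\subsection{Two estimates for free walks}
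Let $Q$ be a cube of side $r\ge L_0$ and put $\rho=r/A_1$. A \textit{cell} is a grid $\rho$-cube. A \textit{hole} is a deterministic cube of side at most $500\rho$. An adapted nearest-neighbour process is \textit{almost simple} on a set if its steps from that set are free, with drift at most $r^{-6/5}$. By fact 3, up to its exit from a subset of diameter $O(r)$ of that set, its law is within $o(1)$ of the law of simple random walk. In the next two proofs, $c$ and $C$ depend only on $d$.

\begin{lemma}\label{l:few}
Let $A$ be large in terms of $d$, and let $A_1$ be large in terms of $A$ and $J$. If $Y$ is almost simple on $29Q$ minus $J$ holes, and $Q'\subset21Q$ has side $r/A$, then
\[
\P\big(\exists t:\ n^+_t(Q')>\tfrac12n_t^-(Q)+\log^2r\big)\le r^{-10}.
\]
\end{lemma}

\begin{proof}
Choose $a\in[2,2.5]$ and $a'\in[23,25]$ so that the inner boundaries $\Sigma$ of $aQ'$ and $\Sigma'$ of $a'Q$ are at distance at least $cr/(AJ)$ from the holes. For $A_1$ large, simple random walk started on $\Sigma\cup\Sigma'$ hits a hole with probability at most $1/A$.

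From $\Sigma$, the process leaves $27Q$ before hitting $1.1Q'$ with conditional probability at least some $c_0=c_0(d)>0$. Every passage counted by $n^+(Q')$ meets $\Sigma$. So, from any stopping time, the number of these passages before the next exit from $27Q$ has a geometric tail of ratio $1-c_0$.

After the first exit from $27Q$, consider the successive trials running from a visit to $\Sigma'$ to the next exit from $27Q$. They contain all the remaining passages. In a trial, let $\xi$ be the number of passages counted by $n^+(Q')$, and let $\zeta$ be the indicator of at least one passage counted by $n^-(Q)$. Given the past, $\P(\zeta=1)\ge c$ and $\P(\xi\ge1)\le C/A$. With $\gamma=c_0/2$,
\[
\E\,e^{\gamma(\xi-\zeta/2)}\le\E\,e^{-\gamma\zeta/2}+\E(e^{\gamma\xi}-1)\le1-c+C/A\le1.
\]
By the maximal inequality for supermartingales, the supremum of the partial sums of $\xi-\zeta/2$ has an exponential tail. So does the number of passages before the first exit from $27Q$. The sum of these two variables bounds $n_t^+(Q')-\frac12n_t^-(Q)-\frac12$ for all $t$. The probability in question is thus at most $Ce^{-c\log^2r}$.
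\end{proof}

\begin{lemma}\label{l:many}
There is $J_0=J_0(d)$ such that the following holds for $A_1$ large. Let $\mathcal E$ be a set of cells in $51Q$, of which between $J_0$ and $J_0+5^d$ lie in $31Q$. Suppose that $Y$ is almost simple, outside three holes, on $15Q'$ for every cell $Q'\subset51Q$ not in $\mathcal E$. Then
\[
\P\big(\exists t:\ n_t^-(Q)\le N_r\text{ and }n_t^+(Q')\ge N_\rho\text{ for all }Q'\in\mathcal E\big)\le r^{-10}.
\]
\end{lemma}

\begin{proof}
Put $\Omega=49Q$. Let $E$ be the part of $\Omega$ covered by the holes and by the cubes $1.1Q'$, $Q'\in\mathcal E$. Let $E_0\subset E$ be the union of the cells of $\mathcal E$ in $31Q$. The process is almost simple on $\Omega\setminus E$. Choose $a\in[4,5]$ so that the inner boundary $\Gamma$ of $aQ$ is at distance at least $cr/J_0$ from $E$. For $A_1$ large, a walk from $\Gamma$ has probability at least $c$ of making a passage counted by $n^-(Q)$ before hitting $E\cup\Omega^c$.

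For simple random walk and $B\subset\Omega\setminus\Gamma$, reversibility gives
\begin{align*}
\Phi(B)&:=\sum_{y\in B}\P_y(\text{hit $\Gamma$ before returning to $B$ or leaving $\Omega$})\\
&\phantom{:}=\sum_{x\in\Gamma}\P_x(\text{hit $B$ before returning to $\Gamma$ or leaving $\Omega$}).
\end{align*}
In particular $\Phi$ is increasing. Let $\psi(x)$ be the summand of the second line for $B=E_0$. Two last-exit decompositions give, for $x\in\Gamma$,
\[
cr^{2-d}\capa(E_0)\le\P_x(\text{hit $E_0$ before leaving $\Omega$})\le\sum_{x'\in\Gamma}G(x,x')\psi(x').
\]
Integrating against the equilibrium measure of $\Gamma$, we obtain
\[
\Phi(E)\ge\Phi(E_0)\ge c\capa(E_0)\ge cJ_0^{1-2/d}\rho^{d-2}.
\]

Let $e(y)$ be the summand of the first line for $B=E$. The sites within distance $5\rho$ of a given hole contribute at most $C\rho^{d-2}$ to $\Phi(E)$, by monotonicity and fact 1. Assign every other site $y$ with $e(y)>0$ to one cell $Q'\in\mathcal E$ with $y\in1.1Q'$. Such a site has a neighbour in $\Omega\setminus E$, so $Y$ is almost simple on $3Q'$.

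For a cell $Q'$ with assigned sites, start a trial at the beginning of each of the successive passages from $1.1Q'$ out of $2.9Q'$. The trial succeeds if the walker visits an assigned site during that passage and then, before coming back to $E\cup\Omega^c$, hits $\Gamma$ and makes a passage counted by $n^-(Q)$. This is decided before the next trial of $Q'$ starts. Since $G_{2.9Q'}\ge c\rho^{2-d}$ on $1.1Q'$, decomposing at the last visit to $E$ shows that the conditional probability of success is at least
\[
c\rho^{2-d}\sum_{y\text{ assigned to }Q'}e(y)-o(1).
\]
There are at most $(51A_1)^d$ cells. Apply Azuma's inequality to the first $N_\rho-1$ trials of each. Outside an event of probability $r^{-10}$, once all cells of $\mathcal E$ have had $N_\rho$ passages, there have been at least
\[
(cJ_0^{1-2/d}-C)(N_\rho-1)
\]
successes. For $J_0$ large this exceeds $N_r$. Different successes use different excursions away from $E$, so $n_t^-(Q)>N_r$ at that time.
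\end{proof}

We now fix $A$ and $A_1$ so that Lemma \ref{l:many} holds, and Lemma \ref{l:few} holds with $J=J_0+3$.

\subsection{Proof of Proposition \ref{p:P}}
Put $\ell=L_k$. By $(\mathrm P_k)$ we need only treat $AL_{k+1}<r\le AL_{k+2}$, and by induction on $r$ we may assume the bound for all smaller sides. We have $\ell^{1+\kappa/2}\le\rho<r\le\ell^{1+3\kappa}\le\ell^{1.01}$. We view our $(k+1)$-world as a $k$-world. Its extra drift is at most $\ell^{-5/4}\le r^{-6/5}$.

There are at most $m=\ell^{0.04}$ grid cubes in $61Q$ with side in $[\ell,\rho]$. Consider those with side larger than $\ell$. By Corollary \ref{c:sys}(c), the probability that two of them, $Q_1$ and $Q_2$, both fail while $101Q_1\cap101Q_2=\emptyset$ is at most $m^2\ell^{-3/2}$. Outside this event, all the failing ones lie in $205Q_0$ for some cell $Q_0\subset63Q$.

Call a cell $Q'$ \textit{worn} at time $t$ if $n_t(Q')\ge N_\rho$. At most $5^d$ cells become worn at any one step. Suppose that \eqref{e:fail} holds at time $t$. Let $t'$ be the minimum of $t$ and of the first time at which $31Q$ contains $J_0$ worn cells. Let $\mathcal E$ be the set of cells in $51Q$ that are worn at time $t'$. One of the following holds:
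\begin{enumerate}
\item[(i)] fewer than $J_0$ cells of $\mathcal E$ lie in $31Q$, and \eqref{e:fail} holds at time $t'$;
\item[(ii)] between $J_0$ and $J_0+5^d$ of them lie in $31Q$, and $n_{t'}(Q)\le N_r$.
\end{enumerate}

There are boundedly many choices for $Q_0$, for $\mathcal E$ and for the cube $Q'$ in \eqref{e:fail}. Fix one, and let $F$ be the corresponding set of paths up to time $t'$. Consider the cells $Q''\subset51Q$, not in $\mathcal E$, such that $21Q''$ misses $205Q_0$. By Lemma \ref{l:chain}, all grid $\ell$-cubes in these cubes $21Q''$ are calm along $F$. We apply Lemma \ref{l:comp} to the family of grid $\ell$-cubes contained in the corresponding cubes $17Q''$.

The resulting processes $Y$ are almost simple on $15Q''$ for every cell $Q''\subset51Q$ not in $\mathcal E$, outside three holes: $250Q_0$ and two cubes of side $3K\ell$. Since $2K\ell\le\rho/100$, paths in $F^+$ realize the event of Lemma \ref{l:few} in case (i), where the worn cells in $31Q$ are counted as holes. In case (ii) they realize the event of Lemma \ref{l:many}. Hence $\pi_0,\pi_1\le r^{-10}$, and
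\[
\P(Q\text{ fails})\le m^2\ell^{-3/2}+C\big(r^{-10}+m^2\ell^{-1}\big)\le r^{-3/4}.\qed
\]

\section{Decay of the interaction}\label{s:irr}

In this section we prove the second induction step.

\begin{proposition}\label{p:I}
If $(\mathrm I_k)$ and $(\mathrm P_k)$ hold, there is $\theta_k$ with $|\theta_k|\le CL_k^{-1/2}$ for which $(\mathrm I_{k+1})$ holds.
\end{proposition}

We write $\ell=L_k$, $L=L_{k+1}=M\ell$, $\eps=\ell^{-1/2}$ and $I=\lfloor\log^4\ell\rfloor$. Let $\Lambda$ be the cube of side $L$ centred at $0$.

\subsection{Simple random walk with one scatterer}
A \textit{run} is a walk started on the inner boundary of $7\Lambda$ and stopped on leaving $9\Lambda$. An \textit{experiment} consists of $I$ runs. Each starting site $x_i$ is a function of the previous exit sites, and the \textit{result} is a $[0,1]$-valued function of all the exit sites.

Let $\E_0$ denote expectation when the runs are simple random walks, and let $p_0$ be the expected result in that case. Put $g_i=G_{9\Lambda}(x_i,\cdot)$. Let $h_i(y)$ be the expected result under $\E_0$, given the first $i-1$ exit sites, when the $i$-th run is currently at $y$. Both functions are harmonic near $6\Lambda$. On $6\Lambda$ their differences of order $j$ are $O(L^{2-d-j})$ and $O(L^{-j})$ respectively.

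Let $U$ be the cube of side $3K\ell$ centred at a site $z\in5\Lambda$. A \textit{scatterer} at $z$ is an arbitrary system whose queries are the sites of the inner boundary of $U$, and whose answers are the sites of the outer boundary of $3U$. It acts as follows: whenever a run hits $U$, the entrance site $a$ is submitted as a query, and the walker is moved to the answer $b$. We call this a \textit{kick}. The scatterer keeps its memory from run to run. Let $p_T$ be the expected result in the presence of the scatterer $T$. We call $T$ \textit{symmetric} if it is invariant under $\mathcal G$ acting around $z$.

\begin{lemma}\label{l:scat}
There is a vector $v_T=O(\ell^{d-1})$ such that
\begin{equation}\label{e:dip}
p_T-p_0=\E_0\sum_ig_i(z)\,v_T\cdot\nabla h_i(z)+O(I^3M^{-d}).
\end{equation}
If $T$ is symmetric, there is a number $\sigma_T=O(\ell^d)$ such that
\begin{equation}\label{e:cond}
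p_T-p_0=\sigma_T\,\E_0\sum_i\nabla g_i(z)\cdot\nabla h_i(z)+O(I^3M^{-d-1}).
\end{equation}
The coefficients are affine in $T$, are unchanged when $T$ is translated, and do not depend on the experiment. The map $T\mapsto v_T$ commutes with $\mathcal G$. All bounds are uniform in $T$.
\end{lemma}

\begin{proof}
The value of $h_i$ at the position of the walker, where $i$ is the current run, evolves as a bounded martingale except at kicks. Hence
\begin{equation}\label{e:kicks}
p_T-p_0=\E\sum_{\text{kicks}}\big(h_i(b)-h_i(a)\big).
\end{equation}

\textit{Entrance law.} For a function $u$ on $U$, put $\mathcal Lu(a)=u(a)-\E_a[u(Z_\varsigma);\varsigma<\infty]$, where $\varsigma$ is the return time to $U$. Then $\mathcal L1$ is the equilibrium measure of $U$, and $\mathcal LG(a,\cdot)=\delta_a$. If $u$ is harmonic on $4U$, then stopping at the minimum of $\varsigma$ and of the exit time of $3U$ gives, by fact 1,
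\begin{equation}\label{e:L}
\|\mathcal Lu\|_1\le C\ell^{d-2}\sup_{4U}|u|.
\end{equation}
For $x\in9\Lambda\setminus(z+\Lambda)$, let $H_x(a)$ be the probability that simple random walk from $x$ enters $U$ at $a$ before leaving $9\Lambda$. The mass of $H_x$ is $O(M^{2-d})$. On $U$ we have
\[
\sum_aH_x(a)G(a,\cdot)=g+\tilde g,\qquad g=G_{9\Lambda}(x,\cdot),\qquad\tilde g=\sum_aH_x(a)(G-G_{9\Lambda})(a,\cdot).
\]
So $H_x=\mathcal L(g+\tilde g)$. On $z+\frac12\Lambda$, the functions $g$ and $\tilde g$ are harmonic, of sizes $O(L^{2-d})$ and $O(M^{2-d}L^{2-d})$. By Taylor's formula and \eqref{e:L}, we have in $\ell^1$ norm
\begin{equation}\label{e:entr}
H_x=\big(g(z)+\tilde g(z)\big)\mathcal L1+\mathcal L\big(\nabla g(z)\cdot(\cdot-z)\big)+O(M^{-d}).
\end{equation}
The first two terms have norms $O(M^{2-d})$ and $O(M^{1-d})$.

\textit{Rounds.} A \textit{round} begins when the walker hits $U$ and ends when it next leaves $z+\Lambda$. Given the past, the number of kicks in a round has a geometric tail, and each kick contributes $O(1/M)$ to \eqref{e:kicks}. At the start, and at the end of each round, the conditional probability of a further round is at most $q=CIM^{2-d}$. Since $d\ge3$, the rounds after the second contribute $O(q^3/M)=O(I^3M^{-d-1})$. The second round contributes $O(q^2/M)=O(I^2M^{-d})$.

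If $T$ is symmetric, the second round gains another factor $1/M$. To see this, let $a_1,a_2$ be the entrance sites of the first two rounds. Let $\xi_1,\xi_2$ be the sequences of exit sites of the runs completed before these rounds. Let $\tau$ be the transcript of the first round and $y$ its final site. The joint law factorizes as
\[
\mu_1(\xi_1,a_1)\,\chi(a_1;\tau,y)\,\mu_2(\xi_1,y;\xi_2,a_2),
\]
where $\mu_1$ and $\mu_2$ have mass at most $q$. By \eqref{e:entr}, each $\mu_j$ is within $O(q/M)$ of the product of its $\xi_j$-marginal with $\mathcal L1/\capa(U)$.

Given $\tau$, the site $y$ is the exit site from $z+\Lambda$ of a walk started at the last answer and conditioned to avoid $U$. By fact 2, the exit laws from the sites of $4U$ are within $O(1/M)$ of the exit law $\nu$ from $z$. Subtracting the paths that hit $U$, and dividing by the probability of avoiding $U$, which is bounded below, we see that the conditioned law is also within $O(1/M)$ of $\nu$.

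These three replacements change the contribution of the second round by $O(q^2/M^2)$. After them, $(\tau,a_2)$ is independent of $\xi_2$, which determines the relevant function $h_i$. The law of $(\tau,a_2)$, and hence that of the kicks of the second round, is invariant under reflection through $z$. The linear part of $h_i$ therefore contributes nothing, and the remainder contributes $O(q^2/M^2)=O(I^2M^{-d-1})$.

\textit{The first round.} Let $\phi(a,h)$ be the expected sum of the increments of $h$ over the kicks of a first round entered at $a$. The first round contributes
\begin{equation}\label{e:first}
\E_0\sum_i\mathbf 1_{\{U\text{ is not hit before run }i\}}\sum_aH_{x_i}(a)\,\phi(a,h_i).
\end{equation}
By Taylor's formula,
\[
\phi(a,h_i)=v(a)\cdot\nabla h_i(z)+\operatorname{tr}\big(B(a)\nabla^2h_i(z)\big)+O(M^{-3}).
\]
Here $v(a)=O(\ell)$ and $B(a)=O(\ell^2)$ are affine and equivariant in $T$. The discrete Hessian $\nabla^2h_i$, with the usual second differences on its diagonal, has trace zero.

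Put $v_T=\sum_a\mathcal L1(a)v(a)$. By \eqref{e:entr}, the inner sum of \eqref{e:first} is $g_i(z)v_T\cdot\nabla h_i(z)+O(M^{-d})$.

Now let $T$ be symmetric. A $\mathcal G$-invariant vector is zero, and a $\mathcal G$-invariant matrix is scalar. So $v_T=0$, the matrix $\sum_a\mathcal L1(a)B(a)$ is scalar, and
\[
\sum_a\mathcal L\big((\cdot-z)_j\big)(a)\,v_{j'}(a)=\sigma_T\delta_{jj'}
\]
for some $\sigma_T$, which is $O(\ell^d)$ by \eqref{e:L}. The inner sum is then $\sigma_T\nabla g_i(z)\cdot\nabla h_i(z)+O(M^{-d-1})$.

The two main terms are $O(M^{1-d})$ and $O(M^{-d})$ respectively. Dropping the indicator in \eqref{e:first} costs $Iq$ times these amounts, which is within the stated errors.
\end{proof}

\begin{lemma}\label{l:drift}
Let $p_{\mathbf b}$ be the expected result when the runs have a drift $\mathbf b$, supported in $5\Lambda$, with $|\mathbf b|\le\vartheta/L$ and $\vartheta$ small. Then
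\[
p_{\mathbf b}-p_0=\frac1d\,\E_0\sum_i\sum_xg_i(x)\,\mathbf b(x)\cdot\nabla h_i(x)+O(I^2\vartheta^{3/2}).
\]
\end{lemma}

\begin{proof}
As in \eqref{e:kicks}, $p_{\mathbf b}-p_0$ is the expectation, under the drifted law, of the sum of $d^{-1}\mathbf b\cdot\nabla h_i$ along the runs. Under both laws the length of a run has conditional second moment $O(L^4)$, so this sum has $L^2$ norm $O(I\vartheta)$. By fact 3 the two laws are within $O(\sqrt I\vartheta)$ in total variation. We conclude by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Proposition \ref{p:I}}
For now, let $\theta_k=\theta$ be any number with $|\theta|\le\eps\log\ell$. By translation we may assume that the cube to be removed is $\Lambda$. Put $R^+=R$ and $R^-=R\setminus\Lambda$. Fix a strategy for the capped box around $\Lambda$, and an event depending on finitely many of its answers and records. Let $p^\pm$ be the probability of this event in $W_{k+1}(R^\pm)$.

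Write $\approx$ for equality up to $O(\eps M^{-1}\log^C\ell)$. This error is $o(L^{-1/2})$. It therefore suffices to find $\theta=O(\eps)$, independent of $R$, of the strategy and of the event, such that $p^+\approx p^-$.

\smallskip
\textit{Step 1: distant cubes act additively.} For either sign, a \textit{switch} is a grid $\ell$-cube in $11\Lambda$ of one of two kinds. A \textit{reinforced switch} is contained in $R^\pm$. A \textit{drift switch} is contained in the layer $\{K\ell<\dist(\cdot,R^\pm)\le(K+1)\ell\}$, and carries the restriction of $\theta\beta_k^{R^\pm}$. Outside $3\Lambda$, the switches and their drifts do not depend on the sign.

To a set $\mathcal A$ of switches of one sign we associate a $k$-world. Its reinforced set is the union of $R\setminus11\Lambda$ and of the reinforced switches in $\mathcal A$. Its extra drift is $\theta\beta_k^{R^\pm}$, restricted to the complement of $11\Lambda$ and to the drift switches in $\mathcal A$. Let $f(\mathcal A)$ be the probability of our event in this world. The set of all switches gives $p^\pm$.

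In each of these worlds, apply $(\mathrm P_k)$ and Lemma \ref{l:chain} to the cube $A\Lambda$. Outside an event of probability $CM^d\ell^{-3/4}$, the following holds until the cap around $\Lambda$ is reached:
\begin{equation}\label{e:good}
n_t(AQ)<N_{A\ell}\ \text{ for all switches }Q,\qquad n_t(7\Lambda,9\Lambda)<I.
\end{equation}
Indeed, each of these passages contains a passage of a grid $\ell$-cube in $AQ$, respectively of a grid $(L/A)$-cube in $7\Lambda$.

Turning off a reinforced switch $Q$ changes the capped box around $Q$ by at most $\eps$, by $(\mathrm I_k)$. For a drift switch, $Q^*$ contains no reinforced site, and the expected time spent in $Q$ before the cap is $O(\ell^2N_{A\ell})$. By fact 3, the change is then at most $\eps\log^3\ell$. Let $Q,Q'$ be switches with $Q^*\cap Q'^*=\emptyset$. We cap both boxes, using \eqref{e:good}, and apply Corollary \ref{c:sys}(b). This shows that every mixed second difference of $f$ in $Q$ and $Q'$ is at most $\ell^{-0.7}$.

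Let $\mathcal O,\mathcal A,\mathcal B$ be disjoint sets of switches, with $Q^*\cap Q'^*=\emptyset$ for all $Q\in\mathcal A$ and $Q'\in\mathcal B$. Summing $O(M^{2d})$ second differences gives
\begin{equation}\label{e:add}
|f(\mathcal O\cup\mathcal A\cup\mathcal B)-f(\mathcal O\cup\mathcal A)-f(\mathcal O\cup\mathcal B)+f(\mathcal O)|\le\ell^{-0.65}.
\end{equation}
A sum of $O(M^d)$ errors of this size is still $\approx0$.

Let $\mathcal R^\pm$ and $\mathcal D^\pm$ be the sets of reinforced switches and of drift switches in $5\Lambda$. For each sign, apply \eqref{e:add} with $\mathcal A$ the switches in $3\Lambda$, $\mathcal B$ those outside $5\Lambda$, and $\mathcal O$ the rest. Then apply it with $\mathcal A=\mathcal R^\pm$, $\mathcal B=\mathcal D^\pm$ and $\mathcal O=\emptyset$. We obtain
\begin{equation}\label{e:split}
p^+-p^-\approx\big(f(\mathcal R^+)-f(\mathcal R^-)\big)+\big(f(\mathcal D^+)-f(\mathcal D^-)\big).
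\end{equation}

From now on, all switches that are on lie in $5\Lambda$. The corresponding worlds agree outside $6\Lambda$, and their steps are simple on $10\Lambda\setminus6\Lambda$. The record of the box around $\Lambda$ does not show what happens in $13\Lambda$. Hence everything that takes place outside the runs from $7\Lambda$ out of $9\Lambda$, together with everything after the cap, defines one randomized experiment, the same for all these worlds. Its result is the indicator of our event. If more than $I$ runs are needed we set the result to $0$, which by \eqref{e:good} changes $f$ by at most $\ell^{-0.7}$. We include the randomization in $\E_0$.

Put $\hat R^\pm=R^\pm\cap5\Lambda$ and
\[
J^\pm=\E_0\sum_i\ \sum_{x\in\hat R^\pm,\ y\notin\hat R^\pm,\ y\sim x}g_i(x)\big(h_i(y)-h_i(x)\big).
\]

\smallskip
\textit{Step 2: reinforced switches.} We show that
\begin{equation}\label{e:gamma}
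f(\mathcal R^\pm)-f(\emptyset)\approx\gamma J^\pm,
\end{equation}
where $\gamma=O(\eps)$ depends only on the rule, on $k$ and on $\theta_0,\dots,\theta_{k-1}$. We drop the sign.

For $s\in\mathcal G$, order the cubes by the image under $s$ of the lexicographic order. Let $\mathcal P_{Q,s}$ be the set of $Q'\in\mathcal R$ that precede $Q$ and satisfy $Q'^*\cap Q^*\ne\emptyset$. Telescoping and \eqref{e:add} give
\begin{equation}\label{e:tele}
f(\mathcal R)-f(\emptyset)\approx\sum_{Q\in\mathcal R}\frac1{|\mathcal G|}\sum_{s\in\mathcal G}\big(f(\mathcal P_{Q,s}\cup\{Q\})-f(\mathcal P_{Q,s})\big).
\end{equation}
Let $z_Q$ be the centre of $Q$ and put $U=3KQ$. Define two scatterers $S_Q$ and $S'_Q$ at $z_Q$ as follows. Each chooses $s$ uniformly, once and for all. It answers a query by running the walker until it leaves $3U$, in the world $W_k(Q\cup\bigcup\mathcal P_{Q,s})$ for $S_Q$ and $W_k(\bigcup\mathcal P_{Q,s})$ for $S_Q'$, with the box around $Q$ capped. These worlds have simple steps outside $U$. By \eqref{e:good}, the term of $Q$ in \eqref{e:tele} is $p_{S_Q}-p_{S_Q'}+O(\ell^{-0.7})$.

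By $(\mathrm I_k)$ the two scatterers are at distance at most $\eps$. Corollary \ref{c:sys}(a) gives scatterers $T_Q,T_Q'$ with
\[
S_Q-S'_Q=\eps(T'_Q-T_Q).
\]
Thus Lemma \ref{l:scat} applies to $p_{S_Q}-p_{S_Q'}$, with coefficients and errors multiplied by $\eps$. The pair $(S_Q,S_Q')$ depends only on the shape of $\hat R\cap U$, and does so equivariantly. There are three cases.

If $U\subset\hat R$, both scatterers are symmetric. Averaging over $\mathcal G$, we may take $T_Q$ and $T_Q'$ symmetric too. By \eqref{e:cond}, the term of $Q$ is
\[
\gamma_0\,\ell^d\,\E_0\sum_i\nabla g_i(z_Q)\cdot\nabla h_i(z_Q)+O(\eps I^3M^{-d-1}),
\]
where $\gamma_0=\ell^{-d}(\sigma_{S_Q}-\sigma_{S_Q'})=O(\eps)$ does not depend on $Q$. The sum of these terms is a Riemann sum of mesh $\ell$. Up to $\approx$, it is $\gamma_0$ times the expected sum over $i$ of
\[
\sum_{\{x,y\}\subset\hat R,\ x\sim y}\big(g_i(y)-g_i(x)\big)\big(h_i(y)-h_i(x)\big).
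\]
Since $h_i$ is harmonic, summation by parts turns this into $\gamma_0J$.

Suppose next that $\hat R\cap U$ is cut out of $U$ by one coordinate hyperplane, with outward normal $e$, and that $Q$ lies in the $j$-th layer of cubes from this hyperplane. Then $v_{S_Q}-v_{S_Q'}$ is invariant under the stabilizer of $e$. So it equals $\gamma_j\ell^{d-1}e$, where $\gamma_j=O(\eps)$ depends only on $j$, and there are boundedly many values of $j$. There are $O(M^{d-1})$ such cubes. By \eqref{e:dip}, their terms form Riemann sums over the faces of $\hat R$, and add up to $\approx\sum_{j\ge1}\gamma_jJ$.

The remaining cubes lie within distance $O(\ell)$ of the codimension-two faces of the grid $L$-cubes. There are $O(M^{d-2})$ of them, and by \eqref{e:dip} each contributes $O(\eps I^3M^{1-d})$. Their sum is $\approx0$. This proves \eqref{e:gamma} with $\gamma=\sum_{j\ge0}\gamma_j$.

\smallskip
\textit{Step 3: drift switches.} We apply Lemma \ref{l:drift} with $\vartheta=|\theta|M$; its error is $\approx0$. The two drifts differ by $\theta(\beta_k^{\hat R^+}-\beta_k^{\hat R^-})$. Away from the codimension-two faces, $\beta_k^{\hat R^\pm}$ equals $1/\ell$ times the outward normal, on a layer of thickness $\ell$ at distance $K\ell$ from the boundary of $\hat R^\pm$. The rest of its support has volume $O(\ell^2L^{d-2})$. By the difference estimates for $g_i$ and $h_i$,
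\[
f(\mathcal D^+)-f(\mathcal D^-)\approx\frac\theta d\,(J^+-J^-).
\]
With \eqref{e:split} and \eqref{e:gamma}, this gives $p^+-p^-\approx(\gamma+\theta/d)(J^+-J^-)$. We take $\theta_k=-d\gamma$.\qed

\section{Transience and applications}\label{s:end}

We now fix $L_0$ large enough for all the preceding estimates. So far we have not used Hypothesis \ref{h:W}.

\subsection{The initial scale}

\begin{lemma}\label{l:base}
There are $N$ and $\eta>0$, depending only on $d$, such that Hypotheses \ref{h:E} and \ref{h:W} imply $(\mathrm I_0)$ and $(\mathrm P_0)$.
\end{lemma}

\begin{proof}
Let $Q$ have side $r\in(L_0,AL_1]$, and consider a process in a $0$-world driven by a strategy for $101Q$. Define a \textit{reference process} in the same way, except that marks in $31Q$ are drawn from $\mu$. Its path is almost simple on $31Q$. From any site of $31Q$, it completes a new passage counted by $n(Q)$ within $Cr$ steps with probability at least $(4d)^{-Cr}$.

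Put $\delta_1=(AL_1)^{-2}$. We can choose $N$, depending only on $AL_1$ and $d$, so that with probability at least $1-\delta_1$ the reference process makes fewer than $N$ steps from $31Q$ before $n_t(Q)$ exceeds $N_r$. Couple the two processes maximally, step by step. The original one is an $x$-process for every reinforced site $x\in31Q$. By Hypothesis \ref{h:W}, the paths and lists agree until $n_t(Q)$ exceeds $N_r$, except with probability at most $\delta_1+(|31Q|+N)\eta$. This is at most $2\delta_1$ for small $\eta$.

Lemma \ref{l:few}, applied to the reference process, now gives $(\mathrm P_0)$. For $(\mathrm I_0)$, let $Q$ be the grid $L_0$-cube to be removed, and apply the coupling to $AQ$ in both worlds. The two reference processes can be realized with the same path and the same lists outside $Q$, because the lists in $Q$ are never read. After the cap, the two boxes evolve identically. Their distance is thus at most $8\delta_1\le L_0^{-1/2}$.
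\end{proof}

\subsection{Proof of Theorem \ref{t:gen}}
By Lemma \ref{l:base} and Propositions \ref{p:P} and \ref{p:I}, both $(\mathrm I_k)$ and $(\mathrm P_k)$ hold for all $k$. The walk $X$ is a.s.\ unbounded by Hypothesis \ref{h:E}.

Given a large $r$, let $Q$ be centred at $0$, with side the power $s$ of $A$ in $[3r,3Ar)$. Choose $k$ with $AL_{k+1}<s\le AL_{k+2}$ and put $\ell=L_k$. Then $r^{0.9}\le\ell\le r^{1-\kappa/2}$. Until $X$ leaves $[-r,r]^d$ we have $n_t(Q)=0$. By Lemma \ref{l:chain} and $(\mathrm P_{k+1})$, all grid $\ell$-cubes in $21Q$ remain calm until then, except with probability $\ell^{-0.7}$.

Let $F$ be any set of paths from $0$ stopped on leaving $[-r,r]^d$. Apply Lemma \ref{l:comp} to those members of $F$ along which these cubes remain calm, with $\mathcal Q$ the family of grid $\ell$-cubes in $3Q$. This gives
\[
\P(X\in F)\le\pi_0+\ell^{-0.4}.
\]
There is no extra drift. So a process $Y$ in the definition of $\pi_0$ makes simple steps on $2Q$, outside a cube of side $3K\ell$ centred at $0$. From the times at which $Y$ and $Z$ first reach distance $\sqrt{\ell r}$, give them the same increments until $Y$ returns to that small cube or leaves $2Q$. The former happens first with probability $O(\sqrt{\ell/r})$. Hence, for some $c=c(d)>0$ and all $r\ge r_0(d)$,
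\begin{equation}\label{e:final}
\P(X\in F)\le\P\big(\text{an initial segment of $Z$ is $r^{1-c}$-close to a member of $F$}\big)+r^{-c}.
\end{equation}
We may stop $Z$ on leaving $[-2r,2r]^d$, so that both laws live on countable sets. Strassen's theorem gives the required coupling. Transience follows as explained in Section \ref{s:main}.\qed

\subsection{Application to weakly VRJP}

\begin{proof}[Proof of Theorem \ref{t:vrjp}]
Rescale time and replace $w$ by $t\mapsto w(s_0+t/w(s_0))/w(s_0)$. We may thus assume that local times start from $0$, that $w(0)=1$ and that $w(t_0)\le1+\delta$. Write $l_y$ for the local time of $y$, and put $\lambda_x=\sum_{y\sim x}w(l_y)\ge2d$. A step from $x$ goes to $y$ with probability $w(l_y)/\lambda_x$. Independently, it adds to $l_x$ an exponential variable $\xi$ of rate $\lambda_x$.

To obtain countably many marks, fix an integer $u\ge1$. Replace $\xi$ by $i/u$, where $i$ is the number of points of an independent Poisson process of rate $u$ in $[0,\xi]$. The mark consists of the direction and of $i$. This defines a rule, and we check both hypotheses uniformly in $u$.

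For a step from $y$ we have
\[
\E\,e^{i/(4u)}=\frac{\lambda_y}{\lambda_y-u(e^{1/(4u)}-1)}\le1+\frac1{2\lambda_y},
\]
and the same bound holds for $\E\,e^{\xi/4}$. The step goes to a given neighbour with probability at least $1/\lambda_y$. In an $x$-process, put $\Sigma=\sum_{y\sim x}l_y$, and let $J$ be the number of reinforced steps into $x$ made so far. Since $(1+\frac1{2\lambda_y})(1-\frac1{2\lambda_y})\le1$,
\begin{equation}\label{e:super}
e^{\Sigma/4}\,2^{-J}\quad\text{is a positive supermartingale.}
\end{equation}

It is therefore a.s.\ bounded. So at the $j$-th visit to $x$ we have $\Sigma\le\Theta+3j$, for some finite random variable $\Theta$. At that visit, each neighbour is chosen with probability at least $1/(2d\,w(\Theta+3j))$. The sum over $j$ diverges, and the conditional Borel--Cantelli lemma gives Hypothesis \ref{h:E}. The same argument shows that the VRJP itself is a.s.\ unbounded.

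When the lists start empty, \eqref{e:super} shows that $\Sigma\le t_0$ during the first $N$ visits to $x$, except with probability $2^Ne^{-t_0/4}$. At these visits all the jump rates lie in $[1,1+\delta]$. Let $\mu$ be the law of the mark when all the rates equal $1$. Split each exponential clock into a clock of rate $1$ and an excess clock. An excess clock rings first with probability at most $\delta$, so the law of the mark is within $\delta$ of $\mu$. Hypothesis \ref{h:W} thus holds if $\delta\le\eta$ and $2^Ne^{-t_0/4}\le\eta$.

Hence \eqref{e:final} holds for every $u$, with the same constants. The monotone function $w$ has countably many discontinuities, and the positive local times of the VRJP after a given number of jumps have no atoms. So, as $u\to\infty$, any fixed number of steps converges in law to the corresponding steps of the VRJP. Thus \eqref{e:final} holds for the VRJP when $F$ is finite, and then for all $F$ by monotone convergence. We conclude as before by Strassen's theorem.
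\end{proof}

\subsection{Other self-interacting walks}

\begin{proof}[Proof of Corollary \ref{c:other}]
In both cases the mark is the direction of the step, and $\mu$ is uniform.

(a) The number of crossings of an edge is read from the lists of its endpoints. At the $j$-th visit of an $x$-process to $x$, each incident edge has at most $j_0+2j$ recorded crossings, where $j_0$ accounts for the initial lists. Each edge is then chosen with probability at least $w(0)/(2d\,w(j_0+2j))$. These bounds are not summable, which gives Hypothesis \ref{h:E}. Hypothesis \ref{h:W} holds with $n_0=2N$ and $\delta=\eta$.

(b) Under the annealed law, the step from $x$ is drawn from the posterior mean of the environment at $x$, given the list of $x$. From any initial list, the subsequent marks at $x$ are a mixture of i.i.d.\ sequences that charge all directions. This gives Hypothesis \ref{h:E}. Given a list of length at most $N$, and for $\delta\le1/(4d)$, the posterior probability that the environment is not within $\delta$ of uniform is at most $2\delta(4d)^N$. So Hypothesis \ref{h:W} holds for small $\delta$.
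\end{proof}

\begin{thebibliography}{99}

\bibitem{BZ} E. Bolthausen and O. Zeitouni, Multiscale analysis of exit distributions for random walks in random environments, Probab. Theory Related Fields {\bf 138} (2007), 581--645.

\bibitem{BK} J. Bricmont and A. Kupiainen, Random walks in asymmetric random environments, Comm. Math. Phys. {\bf 142} (1991), 345--420.

\bibitem{CN} A. Collevecchio and T.-M. Nguyen, Strongly vertex-reinforced jump process on graphs with bounded degree, arXiv:2401.04366.

\bibitem{CNV} A. Collevecchio, T.-M. Nguyen and S. Volkov, Vertex-reinforced jump process on the integers with nonlinear reinforcement, Ann. Appl. Probab. {\bf 32} (2022); arXiv:2004.05927.

\bibitem{CT} A. Collevecchio and P. Tarr\`es, Transience and diffusion for once-reinforced random walk on periodic lattices, arXiv:2612.32408.

\bibitem{DV} B. Davis and S. Volkov, Continuous time vertex-reinforced jump processes, Probab. Theory Related Fields {\bf 123} (2002), 281--300.

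\bibitem{DST} M. Disertori, C. Sabot and P. Tarr\`es, Transience of edge-reinforced random walk, Comm. Math. Phys. {\bf 339} (2015), 121--148.

\bibitem{DSZ} M. Disertori, T. Spencer and M. R. Zirnbauer, Quasi-diffusion in a 3D supersymmetric hyperbolic sigma model, Comm. Math. Phys. {\bf 300} (2010), 435--486.

\bibitem{EK} D. Elboim and G. Kozma, Once-reinforced random walk in high dimensions, arXiv:2601.17972.

\bibitem{LM} D. Lanzenberger and U. Maurer, Coupling of random systems, in {\it Theory of Cryptography (TCC 2020)}, Lecture Notes in Comput. Sci., Springer, 2020.

\bibitem{LL} G. F. Lawler and V. Limic, {\it Random walk: a modern introduction}, Cambridge University Press, 2010.

\bibitem{MPR} U. Maurer, K. Pietrzak and R. Renner, Indistinguishability amplification, in {\it CRYPTO 2007}, 130--149, Lecture Notes in Comput. Sci., 4622, Springer, 2007.

\bibitem{RN} O. Raimond and T.-M. Nguyen, Strongly vertex-reinforced jump process on a complete graph, Ann. Inst. Henri Poincar\'e Probab. Stat. {\bf 57} (2021); arXiv:1810.06905.

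\bibitem{ST} C. Sabot and P. Tarr\`es, Edge-reinforced random walk, vertex-reinforced jump process and the supersymmetric hyperbolic sigma model, J. Eur. Math. Soc. {\bf 17} (2015), 2353--2378.

\bibitem{SZ} C. Sabot and X. Zeng, A random Schr\"odinger operator associated with the vertex reinforced jump process on infinite graphs, J. Amer. Math. Soc. {\bf 32} (2019), 311--349.

\bibitem{Str} V. Strassen, The existence of probability measures with given marginals, Ann. Math. Statist. {\bf 36} (1965), 423--439.

\end{thebibliography}
\end{document}
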